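\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sm}{\mathcal S}
\newcommand{\Er}{\mathcal E}
\newcommand{\tx}{\mathscr H}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\vd}[1]{\partial'_{#1}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{Cov}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}
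\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Local limit theorem and optimal convergence rates\\ in a balanced random environment without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks on $\Z^d$, $d\ge2$, whose jump distributions are i.i.d., have bounded range and have mean zero. No ellipticity of any kind is assumed. We prove a quenched local limit theorem for the continuous-time walk, with relative error $t^{-1/2}$ when $d\ge3$ and $(t^{-1}\log t)^{1/2}$ when $d=2$. Recurrence in the plane follows. In every dimension $d\ge2$ we then obtain the optimal rate $t^{-1/2}$ in the quenched central limit theorem, the rate $R^{-1}$ for the homogenization of the Dirichlet problem, and a Gaussian scaling limit for the invariant measure. For non-elliptic environments neither a local limit theorem nor an algebraic rate of convergence was available, even with nearest-neighbor jumps.
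\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the random walk on $\Z^d$, $d\ge2$, in an i.i.d.\ environment with bounded jumps and zero local drift. A site may allow motion along one line only, and a positive fraction of the sites may be impossible to reach. We show that the sharp quantitative theory of such walks does not depend on ellipticity. The central result is the local limit theorem, Theorem~\ref{thm:llt}. It rests on the large scale regularity estimates of Theorem~\ref{thm:reg}. The same estimates give a Berry--Esseen bound, a rate for the Dirichlet problem, and the scaling limit of the invariant measure (Theorems~\ref{thm:be}--\ref{thm:rho}).

\subsection{Settings}

Fix $K\ge1$. Let $\mathcal M$ be the set of probability measures $\nu$ on $\{e\in\Z^d:0<|e|\le K\}$ with $\sum_e\nu(e)e=0$. A \emph{balanced environment} is a point $\omega=(\omega_x)_{x\in\Z^d}$ of the compact space $\Omega=\mathcal M^{\Z^d}$. For $K=1$ this is the usual condition $\omega_x(e)=\omega_x(-e)$. For larger $K$ no symmetry is required. Put
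\[
Lu(x)=\sum_e\omega_x(e)[u(x+e)-u(x)],\qquad a(x)=\sum_e\omega_x(e)\,e\otimes e .
\]
Let $(Y_t)$ be the Markov process with generator $L$ and let $(X_n)$ be its jump chain. Their law, started from $x$, is $P^x_\omega$, with expectation $E^x_\omega$. We write $P_t=e^{tL}$ and $p_t(x,y)=P^x_\omega(Y_t=y)$. The exit time from a set $B$ is $\tau(B)$.

The environment has law $\PP$, with expectation $\E$. Let $(\theta_x\omega)_y=\omega_{x+y}$. A function $g$ on $\Omega$ is identified with the stationary field $g(x)=g(\theta_x\omega)$. In this way $L$ and $P_t$ also act on functions of the environment. A probability measure $\Q$ on $\Omega$ is \emph{invariant} if $E_\Q[P_tg]=E_\Q[g]$ for all $t$ and all bounded measurable $g$.

A set $D\subset\Z^d$ is \emph{closed} if $x\in D$ and $\omega_x(e)>0$ imply $x+e\in D$. A \emph{sink} is a minimal nonempty closed set.

Let $\B_r(x)$ be the open Euclidean ball and $B_r(x)=\B_r(x)\cap\Z^d$. The center is omitted when it is $0$. For finite $B$, let $\|g\|_{p;B}=(|B|^{-1}\sum_B|g|^p)^{1/p}$. We write $\nabla u(x)=(u(x+e_i)-u(x))_{i\le d}$, and $\nabla^j$ for the array of $j$-fold differences. With $\mathrm H_0$ the constants and $\mathrm H_1$ the affine functions, set
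\[
\D^ju(x)=\inf_{p\in\mathrm H_{j-1}}\ \max_{|y-x|\le K}|u(y)-p(y)|,\qquad j=1,2 .
\]

\subsection{Main assumptions}

The following two conditions hold throughout.
\begin{enumerate}
\item[(A1)] The measures $\omega_x$, $x\in\Z^d$, are i.i.d.\ under $\PP$.
\item[(A2)] The set $U=\{e:\PP(\omega_0(e)>0)>0\}$ generates the group $\Z^d$.
\end{enumerate}
Condition (A2) is a normalization, since one can always restrict to the lattice generated by $U$. It excludes only walks confined to a line. A basic example is the environment in which each site chooses one coordinate axis at random and the walk must step along it.

Constants $c,C>0$ depend on $d$ and $\PP$ and may change between occurrences. We use three pieces of shorthand.
\begin{itemize}
\item For a random variable $Z$ and a number $A>0$, $Z=\OO(A)$ means that $\E\exp(c|Z/A|^c)\le C$, with constants uniform in the parameters ($t,x,y,R,\dots$). Equivalently, $\|Z\|_{L^q(\PP)}\le Cq^CA$ for all $q\ge1$. Such bounds can be added, integrated and multiplied.
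\item Events $(G_r)_{r\ge1}$ are \emph{likely} if $\PP(G_r)\ge1-Ce^{-r^c}$. The intersection of polynomially many translates of likely events, at scales between $r^c$ and $r^C$, is likely.
\item $\la t=1+t$ and $\Gamma_t(x)=\la t^{-d/2}\exp(-c|x|/\la t^{1/2})$. The constant $c$ in $\Gamma$ may be decreased finitely many times.
\end{itemize}
With the last convention, $\|\Gamma_t\|_{\ell^2}\le C\la t^{-d/4}$, $\Gamma_s*\Gamma_t\le C\Gamma_{s+t}$, and $\Gamma_s(x-z)\Gamma_t(z)\le C\Gamma_s(x-z)\Gamma_t(x)$ when $s\le2t$.

\subsection{Earlier results in the literature}

The quenched central limit theorem (QCLT) for uniformly elliptic balanced environments is due to Lawler \cite{L}. Guo and Zeitouni \cite{GZ} extended it to elliptic i.i.d.\ environments, for which they also proved recurrence when $d=2$ and transience when $d\ge3$. Without ellipticity, the following is known from Berger, Deuschel \cite{BD}, Berger, Cohen, Deuschel, Guo \cite{BCDG}, and Berger, Criens \cite{BC}.

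\begin{thmx}\label{thm:A}
Assume {\rm(A1), (A2)} and $K=1$.
\begin{enumerate}[(i)]
\item There is a unique sink and a unique invariant $\Q\ll\PP$, and the QCLT holds.
\item For each fixed $\ep>0$, it is likely that the homogenization error of the Dirichlet problem in $B_R$, with smooth boundary data, is at most $\ep$.
\item An elliptic Harnack inequality holds on large scales, and so does a parabolic one for solutions that obey a growth condition. The walk is transient when $d\ge3$.
\end{enumerate}
\end{thmx}

Part (ii) gives no rate of convergence. Berger and Criens \cite[Section 1.5]{BC} single out the local limit theorem as an open problem. They observe that the known route to it requires a Harnack inequality for the adjoint equation, which their methods do not give.

Under uniform ellipticity much more is known. Deuschel and Guo \cite{DG} proved a local limit theorem. Algebraic rates were obtained by Armstrong, Smart \cite{AS} and Guo, Peterson, Tran \cite{GPT}. For diffusions, Armstrong, Fehrman and Lin \cite{AFL} proved a local limit theorem with a small algebraic rate. Building on Armstrong, Lin \cite{AL} and on their own heat kernel bounds \cite{GT22}, Guo and Tran \cite{GT} proved the next result.

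\begin{thmx}\label{thm:B}
Assume {\rm(A1)}, $K=1$, and $\omega_0(\pm e_i)\ge\kappa>0$ for all $i$. Let $\rho=\mathrm d\Q/\mathrm d\PP$.
\begin{enumerate}[(i)]
\item The average of $\rho$ over $B_R$ equals $1+\OO(R^{-d/2}\log R)$.
\item For $C^4$ solutions, the homogenization error of the Dirichlet problem is $\OO(R^{-1})$ if $d\ge3$, and $\OO(R^{-1}(\log R)^{2+\ep})$ if $d=2$.
\item The QCLT for $X_n$ holds with rate $n^{-1/10}$, $n^{-3/20}$, $n^{-1/5}(\log n)^{1/10}$, $n^{-1/5}$ when $d=2$, $d=3$, $d=4$, $d\ge5$, respectively.
\end{enumerate}
\end{thmx}

In the same setting, Guo, Sprekeler and Tran \cite{GST} improved (ii) for $d\ge3$ and well-prepared boundary data. They use a reflection symmetry that general balanced environments lack. Huang and Ma \cite{HM} recently obtained small algebraic rates for diffusions whose ellipticity constant is positive and has a finite inverse moment of order $d$. Theorems~\ref{thm:A} and~\ref{thm:B} are not used in our proofs.

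\subsection{Main results}

Let $\g_t$ denote the centered Gaussian density with covariance $t\bar a$, where $\bar a$ is defined in the next theorem. For $t\ge2$, let
\[
\delta(t)=\begin{cases}t^{-1/2}(\log t)^{1/2}& d=2,\\ t^{-1/2}& d\ge3.\end{cases}
\]

\begin{theorem}\label{thm:llt}
Assume {\rm(A1), (A2)}. There is a unique invariant probability measure $\Q\ll\PP$. Its density satisfies $\rho=\OO(1)$, and $\bar a=E_\Q[a]$ is positive definite. For all $t\ge2$ and $x,y\in\Z^d$,
\[
p_t(x,y)=\rho(y)\,\g_t(y-x)+\OO\big(\delta(t)\,\Gamma_t(y-x)\big).
\]
\end{theorem}

The power $t^{-1/2}$ cannot be improved. It is attained already in a constant environment with a nonzero third moment.

\begin{corollary}\label{cor:rec}
Assume {\rm(A1), (A2)}. For $\PP$-almost every $\omega$ the following hold.
\begin{enumerate}[(i)]
\item The set $\CC=\{x:\rho(x)>0\}$ is the only sink, and the walk enters it almost surely from every starting point.
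\item The rescaled paths of $X$ and $Y$ converge in law to a Brownian motion with covariance $\bar a$.
\item If $d=2$, the walk visits every site of $\CC$ infinitely often. If $d\ge3$, it is transient.
\item For every $\ep>0$, $\sup_y|p_t(0,y)-\rho(y)\g_t(y)|=o(t^{-(d+1)/2+\ep})$ as $t\to\infty$.
\end{enumerate}
\end{corollary}

We know of no earlier proof of recurrence without ellipticity, or of (i) and (ii) in this generality when $K>1$. The main tool is the following estimate. It holds at every site, inside or outside the sink.

\begin{theorem}\label{thm:reg}
Assume {\rm(A1), (A2)}. There is a stationary field $\tx_x\ge1$ with $\tx_x=\OO(1)$ such that almost surely, for all $t\ge0$, $x,y\in\Z^d$ and $j=1,2$,
\[
p_t(x,y)\le C\tx_y^d\,\Gamma_t(x-y),\qquad
\D^j[p_t(\cdot,y)](x)\le C\tx_x^j\tx_y^d\,\la t^{-j/2}\,\Gamma_t(x-y).
\]
Almost surely, every solution of $Lu=0$ on $\Z^d$ with $u(x)=o(|x|^2)$ is affine.
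\end{theorem}

The last three theorems remove the ellipticity assumption from Theorem~\ref{thm:B} and also sharpen its rates. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:be}
Assume {\rm(A1), (A2)}. For all $d\ge2$ and $t\ge1$,
\[
\sup_{|\ell|=1,\ b\in\R}\Big|P^0_\omega\big(Y_t\cdot\ell\le b\sqrt{t\,\ell\cdot\bar a\ell}\,\big)-\Phi(b)\Big|=\OO(t^{-1/2}).
\]
\end{theorem}

Since $Y_t\cdot e_1$ is an integer, the left side is at least $ct^{-1/2}$ in every environment.

\begin{theorem}\label{thm:dir}
Assume {\rm(A1), (A2)}. Let $\bar u\in C^3(\bar\B_1)$, $f=\frac12\tr(\bar aD^2\bar u)$ and $R\ge2$. Let $u$ solve $Lu(x)=R^{-2}f(x/R)$ in $B_R$, with $u(x)=\bar u(x/|x|)$ outside $B_R$. Then, for all $d\ge2$,
\[
\max_{x\in B_R}|u(x)-\bar u(x/R)|=\OO\big(R^{-1}\|\bar u\|_{C^3(\bar\B_1)}\big).
\]
\end{theorem}

This is the size of the error made in discretizing the boundary data. In particular no logarithm is needed when $d=2$, a point left open in \cite{GT}.

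\begin{theorem}\label{thm:rho}
Assume {\rm(A1), (A2)}.
\begin{enumerate}[(i)]
\item For $R\ge1$, $|B_R|^{-1}\sum_{x\in B_R}\rho(x)=1+\OO(R^{-d/2})$.
\item There is a nonnegative quadratic form $\mathsf Q$ on symmetric matrices with the following property. For $f\in C_c^\infty(\R^d)$, let $\mathsf H_f=\int_0^\infty\g_s*D^2f\dd s$. Then, as $R\to\infty$,
\[
R^{-d/2}\sum_xf(x/R)\,(\rho(x)-1)\ \Longrightarrow\ \mathcal N\Big(0,\int_{\R^d}\mathsf Q(\mathsf H_f(x))\dd x\Big).
\]
\end{enumerate}
\end{theorem}

Here $\mathsf H_f$ is the Hessian of the potential $\phi$ solving $-\frac12\tr(\bar aD^2\phi)=f$. Thus the limit field is the image of a matrix-valued white noise under a singular integral operator.

\begin{remark}
Theorems~\ref{thm:llt}, \ref{thm:reg} and~\ref{thm:be} are proved for the continuous-time walk only. We do not prove that the logarithm in $\delta(t)$ is necessary, and we do not optimize the stochastic integrability. The form $\mathsf Q$ can vanish, for instance if $a$ is deterministic.
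\end{remark}

In \cite{AL,GT} an algebraic rate comes first, by an argument that needs ellipticity, and regularity is deduced from it in the manner of Avellaneda and Lin \cite{AvL}. We reverse this order. Homogenization with a small \emph{fixed} error already gives the bounds of Theorem~\ref{thm:reg} up to a factor $t^{1/10}$. The sensitivity method of Naddaf, Spencer \cite{NS} and Gloria, Otto \cite{GO} tolerates this loss and returns an algebraic rate, which in turn removes the factor. The adjoint walk and lower bounds on $\rho$ are never used. The sharp rates come from one more observation: the averaged heat kernel is a convolution semigroup up to a relative error $t^{-1}\log^2t$.

\section{The sink and the invariant measure}\label{sec:sink}

This section adapts ideas of \cite{BD,BCDG} to general jumps. We start with three bounds that hold in every environment. For $\Lambda,r\ge1$,
\begin{gather}
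E^x_\omega\big[e^{\Lambda|Y_t-x|/r}\big]\le C_\Lambda\quad\text{if }t\le\Lambda r^2,\label{eq:exp}\\
E^x_\omega[\tau(B_r)]\le Cr^2,\qquad P^x_\omega\big(\tau(B_r(x))\le t\big)\le Ct/r^2,\label{eq:exit}\\
\|LP_tf\|_\infty\le t^{-1/2}\|f\|_\infty.\label{eq:poisson}
\end{gather}
The first holds because $Le^{\xi\cdot x}\le C_\Lambda|\xi|^2e^{\xi\cdot x}$ for $|\xi|\le d\Lambda$. The second holds because $1\le L|x|^2\le K^2$. For the third, differentiate the Poisson weights in $P_t=\sum_ne^{-t}\frac{t^n}{n!}(1+L)^n$.

\begin{lemma}\label{lem:avg}
Let $Z=\OO(1)$ be a function on $\Omega$. Suppose that there are functions $Z_r$ of $\omega|_{B_r}$ such that $\{Z=Z_r\}$ is likely. Then for each $\ep>0$ it is likely that the average of $Z$ over $B_R$ is within $\ep$ of $\E Z$.
\end{lemma}

\begin{proof}
After truncation we may assume $|Z_r|\le r$. Take $r=R^{1/10}$. Then $\E Z_r\to\E Z$, and it is likely that $Z=Z_r$ on $B_R$. The average of $Z_r$ is a function of $CR^d$ independent variables, each of which changes it by at most $Cr^{d+1}R^{-d}$. The bounded differences inequality finishes the proof.
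\end{proof}

\subsection{A maximum principle}

For $c_0>0$, let $h(x)$ be the least integer $n\ge1$ such that
\[
E^x_\omega\big|\ell\cdot(Y_{\tau(B_n(x))}-x)\big|\ge c_0\quad\text{for all unit vectors }\ell .
\]
The event $\{h(x)=n\}$ depends only on $\omega|_{B_n(x)}$.

\begin{lemma}\label{lem:h}
If $c_0$ is small enough, then $\PP(h(0)>n)\le Ce^{-cn}$.
\end{lemma}

\begin{proof}
Choose linearly independent $b_1,\dots,b_d\in U$ and $\kappa>0$ with $\PP(\omega_0(b_i)\ge\kappa)\ge\kappa$. Let $\sigma_i$ be the first $m$ with $\omega_{X_m}(b_i)\ge\kappa$, and let $\tau$ be the exit time of $X$ from $B_n$. The walk visits at least $n/K$ distinct sites before $\tau$. Under the averaged law, the environments at successive new sites are i.i.d. Hence $\E P^0_\omega(\sigma_i\ge\tau)\le(1-\kappa)^{n/K}$. So, outside an event of probability $Ce^{-cn}$, we have $P^0_\omega(\sigma_i<\tau)\ge\frac12$ for all $i$.

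Given $\ell$, pick $i$ with $|\ell\cdot b_i|\ge c$. Since $|\ell\cdot X_m|$ is a submartingale,
\[
c\kappa/2\le E^0_\omega\big[|\ell\cdot(X_{\sigma_i+1}-X_{\sigma_i})|;\sigma_i<\tau\big]\le2E^0_\omega|\ell\cdot X_\tau| .\qedhere
\]
\end{proof}

We fix such a $c_0$. The next lemma is a version of the Alexandrov--Bakelman--Pucci estimate; compare \cite[Theorem 3.1]{BD}.

\begin{lemma}\label{lem:abp}
It is likely that, for all $g\ge0$ and $x\in B_R$,
\[
E^x_\omega\int_0^{\tau(B_R)}g(Y_s)\dd s\le CR^2\|g\|_{2d;B_R}.
\]
\end{lemma}

\begin{proof}
We may assume that $h\le R$ on $B_R$ and that $g=0$ outside $B_R$. Call the left side $u(x)$ and extend it by zero. Then $-Lu\le g$ on $\Z^d$. Let $M=\max u$ and $R'=2R+K$. If $|\xi|<M/(2R')$, the maximum of $u(y)-\xi\cdot y$ over $B_{R'}$ is attained in $B_R$. Let $I(x)$ be the set of such $\xi$ for which it is attained at $x$.

For $\xi\in I(x)$, the function $w_\xi(y)=u(x)+\xi\cdot(y-x)-u(y)$ is nonnegative on $B_{R'}$. With $T=\tau(B_{h(x)}(x))$, optional stopping and \eqref{eq:exit} give
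\[
E^x_\omega w_\xi(Y_T)\le Ch(x)^2\max_{B_{h(x)}(x)}g .
\]
For $\xi,\xi'\in I(x)$ we have $|(\xi-\xi')\cdot(Y_T-x)|\le w_\xi(Y_T)+w_{\xi'}(Y_T)$. By the definition of $h$, the diameter of $I(x)$ is therefore at most $Ch(x)^2\max_{B_{h(x)}(x)}g$. Adding up volumes,
\[
(M/R)^d\le C\sum_{y\in B_R}g(y)^dW(y),\qquad W(y)=\sum_xh(x)^{2d}\one_{|x-y|<h(x)} .
\]
By Lemma~\ref{lem:h}, $W=\OO(1)$. Restricting the sum to $h(x)\le r/2$ gives a local approximation of $W$ as in Lemma~\ref{lem:avg}. Hence it is likely that $\|W\|_{2;B_R}\le C$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Let $\A_T=T^{-1}\int_0^TP_s\dd s$. By Lemma~\ref{lem:abp} and \eqref{eq:exit}, for each fixed $\Lambda\ge1$ it is likely that
\begin{equation}\label{eq:occ}
\A_{r^2}g(0)\le C\Lambda^2\|g\|_{2d;B_{\Lambda r}}+C\Lambda^{-2}\quad\text{for all }g:\Z^d\to[0,1],
\end{equation}
with $C$ independent of $\Lambda$.

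\subsection{Uniqueness of the sink and of the invariant measure}

\begin{lemma}\label{lem:sink}
Almost surely there is exactly one sink $\CC$, and every nonempty closed set contains it.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $D$ be nonempty and closed, and let $x\in D$ have minimal norm. Put $\xi=Y_T-x$, where $T=\tau(B_{h(x)}(x))$. Since $x+\xi\in D$, we have $2x\cdot\xi\ge-|\xi|^2$. Since $E^x_\omega\xi=0$, this gives
\[
c_0|x|\le E^x_\omega|x\cdot\xi|\le(h(x)+K)^2 .
\]
By Lemma~\ref{lem:h}, almost surely only finitely many $x$ satisfy this inequality. So there is a finite set $F(\omega)$ that meets every nonempty closed set. A decreasing family of nonempty closed sets thus has nonempty intersection, and every nonempty closed set contains a sink. Distinct sinks are disjoint, so their number $N$ is finite. By ergodicity $N$ is almost surely constant.

\textbf{Step 2.} We use resampling, as in \cite{BCDG}. The linear system $\sum_{e\in U}\nu(e)e=0$ has the positive solution $\nu=\E\omega_0$, and hence a solution in positive integers. So each $-e$, $e\in U$, is a sum of elements of $U$. By (A2), any site can be joined to any other by a path with steps in $U$.

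Suppose $N\ge2$. Then there is a deterministic self-avoiding path $x_0,\dots,x_n$ with steps in $U$ such that the following event has positive probability: $x_0$ lies in a sink $\CC_1$, $x_n$ lies in another sink $\CC_2$, and none of $x_0,\dots,x_{n-1}$ lies in a sink other than $\CC_1$. Resample the environment at $x_0,\dots,x_{n-1}$ to obtain $\omega'$, which has law $\PP$. With positive probability, the above event holds and $\omega'_{x_i}(x_{i+1}-x_i)>0$ for all $i<n$.

In that case, an $\omega'$-closed set containing a resampled site contains $x_n$. It then contains $\CC_2$ strictly, and so it is not a sink. Hence every sink of $\omega'$ avoids the resampled sites, and is a sink of $\omega$ different from $\CC_1$. Thus $\omega'$ has fewer than $N$ sinks, a contradiction.
\end{proof}

\begin{proposition}\label{prop:Q}
There is a unique invariant probability measure $\Q\ll\PP$, and it is ergodic. Its density $\rho$ is in $L^p(\PP)$ for some $p>1$ and is positive on $\CC$. The measure $\bar\omega(e):=E_\Q[\omega_0(e)]$ has support $U$. For every bounded $\psi$, $\A_T\psi\to E_\Q\psi$ in $L^1(\PP)$ as $T\to\infty$.
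\end{proposition}

\begin{proof}
Define $\Q_t(g)=\E[\A_tg]$. By \eqref{eq:occ}, for measurable $g:\Omega\to[0,1]$ and every $\Lambda\ge1$,
\begin{equation}\label{eq:Qt}
\limsup_{t\to\infty}\Q_t(g)\le C\Lambda^2\|g\|_{L^{2d}(\PP)}+C\Lambda^{-2}.
\end{equation}
Let $\Q$ be a weak limit point of $\Q_t$. It is invariant because $P_t$ preserves continuous functions on $\Omega$. Optimizing in $\Lambda$ gives $\Q(g)\le C\|g\|_{L^{2d}(\PP)}^{1/2}$ for continuous $g$, and then for measurable $g$ by approximation. So $\Q(A)\le C\PP(A)^{1/(4d)}$, which implies $\Q\ll\PP$ and $\rho\in L^p(\PP)$ for some $p>1$.

Let $\rho'\PP$ be any invariant probability measure. The identity $\E[\rho'L\one_{\rho'=0}]=0$ shows that $\{x:\rho'(x)>0\}$ is almost surely closed. This set is nonempty by ergodicity of $\PP$, so it contains $\CC$. Therefore no two absolutely continuous invariant measures are mutually singular. It follows that each of them is ergodic and that there is only one.

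The event $\{0\in\CC\}$ says that $0$ can be reached from every site, so it is independent of $\omega_0$. It has positive probability, and hence $\bar\omega(e)>0$ for $e\in U$.

By uniqueness, $\Q_t\to\Q$ weakly. By \eqref{eq:Qt} and approximation, $\Q_t(g)\to\Q(g)$ for all bounded measurable $g$. Let $E_\Q\psi=0$. Since $\|\A_t\psi-\A_t\A_T\psi\|_\infty\le2T\|\psi\|_\infty/t$, we get $\limsup_t\E|\A_t\psi|\le E_\Q|\A_T\psi|$. The right side tends to $0$ by the ergodic theorem.
\end{proof}

In particular $\bar a>0$. Let $\bar L$ and $\bar P_t$ be the generator and semigroup of the constant environment $\bar\omega$. We write $\bar P_tf=\bar p_t*f$. The standard bounds on $\bar p_t$ are collected in Lemma~\ref{lem:bar}.

\section{Homogenization with a small fixed error}\label{sec:weak}

We measure the error in two ways. For $r\ge1$, define
\begin{align*}
\Sm_r&=\sup\big\{|(P_t-\bar P_t)f(0)|:\ t\le r^2,\ \ r^j|\nabla^jf(y)|\le e^{|y|/r}\text{ for }j=2,3\text{ and all }y\big\},\\
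\Er_r&=\sup\big\{|J_{r^2}f(0)|:\ \|f\|_\infty\le1\big\},\qquad\text{where }J_t=(P_t-\bar P_t)P_{t/4}.
\end{align*}
The first quantity concerns smooth data and the second rough data. Their translates are $\Sm_r(x)$ and $\Er_r(x)$. The aim of this section is to show that both are small. For $K=1$, statements close to Lemmas~\ref{lem:smooth}, \ref{lem:osc} and~\ref{lem:holder} are proved in \cite{BCDG,BC}, the last two by coupling.

\subsection{Smooth data}

Let $\psi_e(x)=\omega_x(e)-\bar\omega(e)$ and $\Psi_T=\sum_{e\in U}|\A_T\psi_e|$. Note that $E_\Q\psi_e=0$.

\begin{lemma}\label{lem:smooth}
For $r,T\ge1$,
\begin{equation}\label{eq:smooth}
\Sm_r\le CT/r+C\big(\A_{r^2}\Psi_T^2(0)\big)^{1/2}.
\end{equation}
For every $\ep>0$, the event $\{\Sm_r\le\ep\}$ is likely.
\end{lemma}

\begin{proof}
Let $f,t$ be as in the definition of $\Sm_r$ and put $w_s=\bar P_{t-s}f$. Since $L-\bar L$ annihilates affine functions, Duhamel's formula reads
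\[
(P_t-\bar P_t)f=\sum_e\int_0^tP_s(\psi_eg_{e,s})\dd s,\qquad g_{e,s}(y)=w_s(y+e)-w_s(y)-e\cdot\nabla w_s(y).
\]
Fix $e$ and drop it from the notation. By \eqref{eq:exp}, $|g|+r|\nabla g|+r|\partial_sg|\le Cr^{-2}e^{|y|/r}$. The function $\phi=\int_0^T(1-s/T)P_s\psi\dd s$ satisfies $|\phi|\le T$ and $L\phi=\A_T\psi-\psi$. Hence
\[
\psi g=g\,\A_T\psi-(L+\partial_s)(\phi g)+O(Tr^{-3}e^{|y|/r}).
\]
Apply $P_s$, evaluate at $0$, and integrate over $[0,t]$. The second term gives a total derivative and contributes $O(Tr^{-2})$. The third contributes $O(T/r)$. For the first, use the Cauchy--Schwarz inequality and \eqref{eq:exp}. This proves \eqref{eq:smooth}.

The functions $\Psi_T$ are uniformly bounded, and $\E\Psi_T^{4d}\to0$ by Proposition~\ref{prop:Q}. Each $\Psi_T$ is continuous on $\Omega$, so it is a uniform limit of functions of finitely many sites, to which Lemma~\ref{lem:avg} applies. The last claim follows from \eqref{eq:smooth} and \eqref{eq:occ}, on choosing first $\Lambda$ and then $T$ large.
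\end{proof}

\subsection{H\"older estimates}

For $\Lambda,c_1>0$, let $G_r$ be the following event. For every $A\subset B_r$ with $|A|\ge(1-c_1)|B_r|$ and every $x\in B_{3r}$, the walk from $x$ hits $A$ before leaving $B_{\Lambda r}$ with probability at least $c_1$. This event depends only on $\omega|_{B_{\Lambda r}}$.

\begin{lemma}\label{lem:hit}
For suitable $\Lambda\ge4$ and $c_1\in(0,1)$, the event $G_r$ is likely.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:smooth} to a smooth bump function supported in $B_r$, and use the central limit theorem for $\bar P_t$. We find $c_2>0$ such that it is likely that, from every $x\in B_{3r}$, the expected time spent in $B_r$ during $[0,r^2]$ is at least $c_2r^2$. By \eqref{eq:exit}, choose $\Lambda$ with $P^x_\omega(\tau(B_{\Lambda r})\le r^2)\le c_2/4$. By Lemma~\ref{lem:abp}, choose $c_1\le c_2/2$ so small that it is likely that the expected time in $B_r\setminus A$ before $\tau(B_{\Lambda r})$ is at most $c_2r^2/4$, for all $A$ as above. Then the expected time in $A$ before $\tau(B_{\Lambda r})\wedge r^2$ is at least $c_2r^2/2$.
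\end{proof}

The next proof uses the covering argument of Krylov and Safonov \cite{KS}, arranged as in Savin \cite{Sa}. We stop it at a fixed scale, where the uniqueness of the sink takes over.

\begin{lemma}\label{lem:osc}
There are an integer $\Lambda'\ge2$ and $\theta<1$ such that it is likely that, for all $u:\Z^d\to\R$,
\[
\osc_{B_R}u\le\theta\osc_{B_{\Lambda'R}}u+CR^2\|Lu\|_\infty .
\]
\end{lemma}

\begin{proof}
Call $z$ \emph{good} if both of the following hold:
\begin{enumerate}[(a)]
\item the translate to $z$ of $G_r$ holds for all integers $r\ge R_0$;
\item some site $y$ is hit before $\tau(B_{R_1}(z))$ with probability at least $\kappa$ from every point of $B_{R_0}(z)$.
\end{enumerate}
By Lemmas~\ref{lem:hit} and~\ref{lem:sink}, we can choose an integer $R_0$, and then $R_1$ and $\kappa>0$, so that $\PP(0\text{ is good})>3/4$. By Lemma~\ref{lem:avg}, it is likely that at least half of the sites of $B_R$ are good. Assume this, and assume $R\ge R_1$.

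Let $\Lambda'\ge2\Lambda+1+K$. After subtracting the solution of a Dirichlet problem, which is at most $CR^2\|Lu\|_\infty$ in size by \eqref{eq:exit}, we may assume $Lu=0$ in $B_{(2\Lambda+1)R}$. Normalize so that $0\le u\le1$ in $B_{\Lambda'R}$. Put $m=\min_{B_R}u$ and
\[
E_k=\{x\in B_{\Lambda'R}:u(x)\le c_1^{-k}m\},\qquad D_k=\{z\in B_R\text{ good}:\dist(z,E_k)\ge R_0\}.
\]
For $z\in D_k$, let $r=\lfloor\dist(z,E_k)\rfloor\in[R_0,2R]$. Then $B_r(z)$ misses $E_k$, while $B_{3r}(z)$ contains some $x\in E_k$. If $B_r(z)\setminus E_{k+1}$ had at least $(1-c_1)|B_r|$ points, then (a) and optional stopping would give $u(x)>c_1^{-k}m$, which is false. So $B_r(z)$ contains at least $c_1|B_r|$ points of $E_{k+1}\setminus E_k$. Vitali's covering lemma gives $|D_k|\le C|E_{k+1}\setminus E_k|$. Since $D_k$ decreases in $k$, summing yields $N|D_N|\le C|B_R|$. Fix $N$ so that $|D_N|\le|B_R|/8$.

The same argument applies to $1-u$, with $m'=\min_{B_R}(1-u)$. Hence there are a good site $z$ and points $x,x'\in B_{R_0}(z)$ with $u(x)\le c_1^{-N}m$ and $1-u(x')\le c_1^{-N}m'$. With $y$ as in (b),
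\[
\kappa=\kappa u(y)+\kappa(1-u(y))\le u(x)+1-u(x')\le c_1^{-N}(m+m').
\]
Thus $\osc_{B_R}u=1-m-m'\le1-\kappa c_1^N$.
\end{proof}

To pass to the heat equation, we treat it as an elliptic equation on small scales, using \eqref{eq:poisson}. The remaining scales are handled by homogenization.

\begin{lemma}\label{lem:holder}
There is $\alpha\in(0,\frac12]$ such that the following is likely. For every $f$ with $\|f\|_\infty\le1$, the function $g=P_{r^2/4}f$ satisfies
\[
|g(x)-g(y)|\le Ce^{|x|/r}r^{-\alpha}\big(|x-y|\vee r^{1/4}\big)^\alpha\quad\text{for all }x,y .
\]
\end{lemma}

\begin{proof}
Let $u_t=P_{t+r^2/8}f$ for $0\le t\le r^2/8$.

\textbf{Step 1.} By \eqref{eq:poisson}, $|Lu_t|\le C/r$. It is likely that Lemma~\ref{lem:osc} applies at all centers $x\in B_{r^2}$ and all integer radii $R\in[r^{1/4},r^{1/3}]$. Iterating it gives $\alpha_0\in(0,1]$ such that
\begin{equation}\label{eq:small}
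\osc_{B_R(x)}u_t\le C(R/r^{1/3})^{\alpha_0}+Cr^{-1/3}
\end{equation}
for these $x$ and $R$. Set $\alpha=\alpha_0/12$.

\textbf{Step 2.} Let $H$ be the least constant such that, for all $0<t\le r^2/8$ and all $x,y$,
\begin{equation}\label{eq:H}
|u_t(x)-u_t(y)|\le He^{|x|/r}t^{-\alpha/2}\ell^\alpha,\qquad\ell=|x-y|\vee r^{1/4}.
\end{equation}
It is finite, and we must show $H\le C$. Let $\ep\in(0,1)$ and $N\ge1$ be constants to be chosen. If $|x|\ge r^2$ or $t\le2N\ell^2$, then \eqref{eq:H} holds with $C_N$ in place of $H$, because $|u_t|\le1$. If $|x|<r^2$ and $\ell\le r^{1/4}/\ep$, it holds with $C_\ep$ by \eqref{eq:small}.

In the remaining case put $\sigma=N\ell^2\le t/2$, $\lambda=\ep\ell\ge r^{1/4}$, $w=u_{t-\sigma}$, $v=\bar P_{\lambda^2}w$ and $M=He^{|x|/r}t^{-\alpha/2}$. Apply \eqref{eq:H} to $w$ and use Lemma~\ref{lem:bar}(a). This gives
\begin{gather}
|w-v|(z)+\lambda^j|\nabla^jv(z)|\le CM\lambda^\alpha e^{|z-x|/r}\quad(j=2,3),\label{eq:moll}\\
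|\bar P_\sigma v(x)-\bar P_\sigma v(y)|\le CM\ell\,\sigma^{(\alpha-1)/2}.\notag
\end{gather}
By Lemma~\ref{lem:smooth}, it is likely that $\Sm_{\sqrt\sigma}\le(\ep/\sqrt N)^3$ at $x$ and $y$, for all the polynomially many choices of $x,y$. Then \eqref{eq:moll} and \eqref{eq:exp} give $|P_\sigma w-\bar P_\sigma v|\le CM\lambda^\alpha$ at both points. Since $u_t=P_\sigma w$,
\[
|u_t(x)-u_t(y)|\le CM\ell^\alpha\big(\ep^\alpha+N^{-1/4}\big),
\]
with $C$ independent of $\ep$ and $N$. Choose $\ep$ and $N$ so that the right side is at most $\frac12M\ell^\alpha$. Then $H\le\max(C_N,C_\ep,H/2)$, as required.
\end{proof}

\begin{corollary}\label{cor:rough}
Let $\ep_r\in(0,1]$, with $\ep_r\ge1/r$ for large $r$. If $\{\Sm_r\le\ep_r\}$ is likely, then so is $\{\Er_r\le C\ep_r^{\alpha/4}\}$, with $C$ independent of $(\ep_r)$.
\end{corollary}

\begin{proof}
Let $g$ be as in Lemma~\ref{lem:holder}, $\lambda=\ep_r^{1/4}r$ and $v=\bar P_{\lambda^2}g$. As in \eqref{eq:moll}, $|g-v|+\lambda^j|\nabla^jv|\le C(\lambda/r)^\alpha e^{|\cdot|/r}$ for $j=2,3$. Hence $|(P_{r^2}-\bar P_{r^2})g(0)|\le C(\lambda/r)^\alpha+C(r/\lambda)^3\Sm_r$.
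\end{proof}

\section{Large scale \texorpdfstring{$C^{0,1}$}{Lipschitz} and \texorpdfstring{$C^{1,1}$}{C11} estimates}\label{sec:reg}

\subsection{A deterministic iteration}

The following iteration is in the spirit of \cite{AvL,AL}. It keeps track of the loss caused by errors that are not summable. Let $r_k=2^k$, and for $j=1,2$ define
\[
[f]_{j,r}=r^{-j}\inf_{p\in\mathrm H_{j-1}}\sup_xe^{-|x|/r}|f(x)-p(x)|,\qquad [f]_{*,r}=r^d\sup_xe^{|x|/r}|f(x)|.
\]

\begin{proposition}\label{prop:iter}
Fix $\omega$, an integer $k_0\ge0$ and numbers $\ep_k\le1$. Suppose that for all $k\ge k_0$,
\begin{equation}\label{eq:hyp}
\ep_k\ge e^{-r_k/2}\quad\text{and}\quad\Er_{r_k}(x)\le\ep_k^2\ \text{ for all }x\in B_{r_k^2}.
\end{equation}
Put $\tx=r_{k_0}$ and $\Pi_t=\exp\big(C\sum_{k\ge k_0,\,r_k^2\le t}\ep_k\big)$. Then, for all $t\ge0$ and $j=1,2$,
\begin{equation}\label{eq:iter}
p_t(x,0)\le C\Pi_t\tx^d\,\Gamma_t(x),\qquad\D^jP_tf(0)\le C\Pi_t\tx^j\,[f]_{j,\la t^{1/2}} .
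\end{equation}
If $t\ge\tx^2$, we also have $[P_tf]_{j,\tx}\le C\Pi_t[f]_{j,\la t^{1/2}}$.
\end{proposition}

\begin{proof}
If $t\le16\tx^2$, all claims follow from \eqref{eq:exp} and the fact that $P_t$ fixes affine functions. So let $t>16\tx^2$.

\textbf{Step 1.} We record two bounds. First, let $|w|\le e^{\gamma|\cdot|/r_k}$ with $|\gamma|\le2$. The $\ell^1$ norm of the kernel $J_{r_k^2}(x,\cdot)$ is $\Er_{r_k}(x)\le2$. By the Cauchy--Schwarz inequality, \eqref{eq:exp} and \eqref{eq:hyp},
\begin{equation}\label{eq:Jw}
|J_{r_k^2}w(x)|\le C\Er_{r_k}(x)^{1/2}e^{\gamma|x|/r_k}\le C\ep_ke^{(\gamma+1/2)|x|/r_k}.
\end{equation}
Second, for $1\le r\le R/2$ and $R^2/4\le s\le R^2$,
\begin{equation}\label{eq:smoothing}
[\bar P_sw]_{j,r}\le C[w]_{j,R},\qquad[\bar P_sw]_{*,R}\le C[w]_{*,r}.
\end{equation}
Indeed, Lemma~\ref{lem:bar}(a) gives $|\nabla^j\bar P_sw|\le C[w]_{j,R}e^{|x|/R}$. The first inequality then follows from Taylor's formula and $|x|^je^{|x|/R}\le Cr^je^{|x|/r}$. The second follows from $\bar p_s(x-y)\le CR^{-d}e^{-|x|/R}e^{|y|/R}$.

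\textbf{Step 2.} Let $s_k=r_{k_0}^2+\dots+r_{k-1}^2\le r_k^2/3$, and let $n$ be maximal with $r_{n+2}^2\le t$. For $k_0\le k\le n+2$, put $u_k=P_{t-s_k}f$ and $N_k=[u_k]_{j,r_k}$. By \eqref{eq:exp}, $N_{n+1}+N_{n+2}\le C[f]_{j,\la t^{1/2}}$. For $k\le n$, set
\[
\eta_k:=u_k-\bar P_{r_k^2}u_{k+1}=J_{r_k^2}P_{15r_k^2/4}\,u_{k+2}.
\]
The operator on the right annihilates affine functions. So \eqref{eq:exp} and \eqref{eq:Jw} with $\gamma=1/4$ give $[\eta_k]_{j,r_k}\le C\ep_kN_{k+2}$. Now
\[
u_l=\eta_l+\sum_{l<k\le n}\bar P_{s_k-s_l}\eta_k+\bar P_{s_{n+1}-s_l}u_{n+1},
\]
and \eqref{eq:smoothing} gives $N_l\le C[f]_{j,\la t^{1/2}}+C\sum_{l\le k\le n}\ep_kN_{k+2}$. By the discrete Gronwall inequality, $[P_tf]_{j,\tx}=N_{k_0}\le C\Pi_t[f]_{j,\la t^{1/2}}$. Also $\D^ju(0)\le C\tx^j[u]_{j,\tx}$ for every $u$.

\textbf{Step 3.} Put $v_k=p_{s_k}(\cdot,0)$, and now let $N_k=[v_k]_{*,r_k}$. By \eqref{eq:exp}, $N_{k_0}+N_{k_0+1}\le C\tx^d$. For $k>k_0$, set
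\[
\eta_k:=v_{k+1}-\bar P_{r_k^2}v_k=J_{r_k^2}v_{k-1}.
\]
By \eqref{eq:Jw} with $\gamma=-2$, $[\eta_k]_{*,r_k}\le C\ep_kN_{k-1}$. Since
\[
v_{l+1}=\eta_l+\sum_{k_0<k<l}\bar P_{s_{l+1}-s_{k+1}}\eta_k+\bar P_{s_{l+1}-s_{k_0+1}}v_{k_0+1},
\]
\eqref{eq:smoothing} gives $N_{l+1}\le C\tx^d+C\sum_{k_0<k\le l}\ep_kN_{k-1}$. Hence $N_n\le C\Pi_t\tx^d$. Finally, $p_t(\cdot,0)=P_{t-s_n}v_n$ with $t\le Cr_n^2$, and \eqref{eq:exp} yields the heat kernel bound.
\end{proof}

\subsection{An algebraic rate: proof of Theorem~\ref{thm:reg}}

Let $\omega'$ be an independent copy of $\omega$. For $z\in\Z^d$, a prime on a function of the environment means that $\omega_z$ is replaced by $\omega'_z$, and $\vd zZ=Z'-Z$. We use two forms of the Efron--Stein inequality. The first is
\[
\|Z-\E Z\|_{L^q}\le C\sqrt q\,\Big\|\Big(\sum_z(\vd zZ)^2\Big)^{1/2}\Big\|_{L^q},\qquad q\ge2,
\]
from \cite[Theorem 3]{BBLM}. With Minkowski's inequality it shows that
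\begin{equation}\label{eq:ES}
\vd zZ=\OO(A_z)\text{ for all }z\quad\Longrightarrow\quad Z-\E Z=\OO(\|A\|_{\ell^2}).
\end{equation}
The second is the covariance bound \cite[Lemma 3]{GO}, in the form used in \cite{GT}:
\begin{equation}\label{eq:cov}
|\cov(Z,\tilde Z)|\le\sum_z\|\vd zZ\|_{L^2}\|\vd z\tilde Z\|_{L^2}.
\end{equation}
Set $\Delta_zu=\sum_e(\omega'_z(e)-\omega_z(e))u(z+e)$. It vanishes on affine functions, and by Duhamel's formula
\begin{equation}\label{eq:sens}
(P_t'-P_t)f(x)=\int_0^tp_{t-s}(x,z)\,\Delta_zP_s'f\dd s,\qquad|\Delta_zu|\le2\D^2u(z).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
\textbf{Step 1.} Take $\ep_k=\ep$, a constant so small that $\Pi_t\le C\la t^{1/10}$. By Lemma~\ref{lem:smooth} and Corollary~\ref{cor:rough}, $\{\Er_r\le\ep^2\}$ is likely. So the least $k_0$ satisfying \eqref{eq:hyp} has $r_{k_0}=\OO(1)$. By \eqref{eq:iter} and stationarity, for every $\psi=\psi_e$,
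\[
p_t(0,z)=\OO\big(\la t^{1/10}\Gamma_t(z)\big),\qquad\D^2P_t\psi(z)=\OO\big(\la t^{-9/10}\big).
\]

\textbf{Step 2.} By \eqref{eq:sens},
\[
\vd zP_t\psi(0)=p_t(0,z)\,\vd z\psi(z)+\int_0^tp_{t-s}(0,z)\,\Delta_zP'_s\psi'\dd s .
\]
Since $d\ge2$, we have $\|\Gamma_t\|_{\ell^2}\le C\la t^{-1/2}$. So \eqref{eq:ES} gives
\[
P_t\psi-\E P_t\psi=\OO\Big(\la t^{-2/5}+\int_0^t\la{t-s}^{-2/5}\la s^{-9/10}\dd s\Big)=\OO\big(\la t^{-3/10}\big).
\]
As $E_\Q P_t\psi=0$, we have $\E P_t\psi=-\E[\rho\,(P_t\psi-\E P_t\psi)]$. By H\"older's inequality and $\rho\in L^p$ with $p>1$, we conclude that
\begin{equation}\label{eq:decay}
P_t\psi_e=\OO\big(\la t^{-3/10}\big).
\end{equation}

\textbf{Step 3.} Take $T=r^{1/2}$. By \eqref{eq:decay}, it is likely that $\Psi_T\le r^{-1/8}$ on $B_{r^2}$. By \eqref{eq:smooth} and \eqref{eq:exp}, $\{\Sm_r\le r^{-1/10}\}$ is likely. By Corollary~\ref{cor:rough}, $\{\Er_r\le r^{-4\beta}\}$ is likely for some $\beta\in(0,\frac14)$, which we take irrational for later use. Since $\Sm_r$ and $\Er_r$ are bounded,
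\begin{equation}\label{eq:alg}
\Sm_r=\OO(r^{-1/10}),\qquad\Er_r=\OO(r^{-4\beta}).
\end{equation}

Now apply Proposition~\ref{prop:iter} again, with $\ep_k=r_k^{-2\beta}$ and the least admissible $k_0$. This time $\Pi_t\le C$ and $\tx=\OO(1)$. The first bound of \eqref{eq:iter} is the heat kernel estimate. The second, centered at $x$ and applied at time $t/2$ to $f=p_{t/2}(\cdot,y)$, gives the estimate on $\D^j$. Finally, if $Lu=0$ and $u=o(|x|^2)$, then $u=P_tu$ and $[u]_{2,\tx}\le C[u]_{2,\la t^{1/2}}\to0$. So $u$ is affine.
\end{proof}

We will use Theorem~\ref{thm:reg} in three forms. First, if $f$ is a possibly random function, $p$ is affine and $f(y)-p(y)=\OO(F(y))$, then
\begin{equation}\label{eq:R1}
\D^2P_sf(z)=\OO\big(\la s^{-1}\,\Gamma_s*F(z)\big).
\end{equation}
Second, let $f$ be deterministic with $|\nabla^2f|\le A\Gamma_t$. Taking for $p$ the Taylor polynomial of $f$ at $z$, we get
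\begin{equation}\label{eq:R2}
\D^2P_sf(z)=\OO\big(A\,\Gamma_t(z)\big)\quad\text{for }s\le2t .
\end{equation}
Third, $J_t(x,y)=\OO(\Gamma_t(x-y))$, and $|J_tw(x)|^2\le\Er_{\sqrt t}(x)\sum_y|J_t(x,y)|w(y)^2$. So by \eqref{eq:alg}, for $t\ge1$ and possibly random $w$,
\begin{equation}\label{eq:R3}
w=\OO(\Gamma_t)\quad\Longrightarrow\quad J_tw=\OO\big(t^{-\beta}\Gamma_t\big).
\end{equation}

\section{The local limit theorem}\label{sec:llt}

We follow the heat kernel along doubling times, as in the renormalization method of Bricmont and Kupiainen \cite{BK}; see also \cite{AFL}. Fix $t_0\in[1,2)$ and let $t_k=2^kt_0$ for $k\ge-1$. Constants do not depend on $t_0$, so every $t\ge1$ is covered. For a function $\zeta$ on $\Z^d$, let $m_j(\zeta)=\sum_x\zeta(x)\,x^{\otimes j}$. Put
\[
u_t=p_t(\cdot,0),\qquad V_t=m_0(u_t),\qquad F_t=u_t-\rho(0)\,\bar p_t .
\]

\subsection{A first estimate}

\begin{proposition}\label{prop:first}
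We have $\rho=\OO(1)$ and $F_t=\OO(\la t^{-\beta}\Gamma_t)$. In particular $V_t-\rho=\OO(\la t^{-\beta})$.
\end{proposition}

\begin{proof}
For $k\ge0$, Theorem~\ref{thm:reg} and \eqref{eq:R3} give
\[
\zeta_k:=u_{t_{k+1}}-\bar P_{t_k}u_{t_k}=J_{t_k}u_{3t_k/4}=\OO\big(t_k^{-\beta}\Gamma_{t_k}\big).
\]
So $V_{t_{k+1}}-V_{t_k}=m_0(\zeta_k)=\OO(t_k^{-\beta})$, and $V_{t_k}$ converges in every $L^q$ to some $V=\OO(1)$. By stationarity, $\E[V_tg]=\E[P_tg]$ for bounded $g$. Hence $\E V=1$, and $\E[VLg]=0$ by \eqref{eq:poisson}. So $V\PP$ is invariant, and $V=\rho$ by Proposition~\ref{prop:Q}.

Set $\zeta_{-1}=F_{t_0}$. Since $F_{t_{k+1}}=\bar P_{t_k}F_{t_k}+\zeta_k$ and $m_0(F_{t_k})\to0$, we have $\sum_{k\ge-1}m_0(\zeta_k)=0$. Therefore $F_{t_n}=T_n[\zeta]$, where $T_n$ is the linear map
\[
T_n[\zeta]=\sum_{k=-1}^{n-1}\bar p_{t_n-t_{k+1}}*\zeta_k-\bar p_{t_n}\sum_{k=-1}^\infty m_0(\zeta_k).
\]
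Let $(\zeta_k)$ be any sequence with $\zeta_k=\OO(t_k^{-\gamma}\Gamma_{t_k})$, where $0<\gamma\le3/4$. By \eqref{eq:T1},
\begin{equation}\label{eq:Tn}
T_n[\zeta]=-\Big(\sum_{k<n}m_1(\zeta_k)\Big)\cdot\nabla\bar p_{t_n}+\OO\big(t_n^{-\gamma}\Gamma_{t_n}\big).
\end{equation}
Since $m_1(\zeta_k)=\OO(t_k^{1/2-\gamma})$, it follows that
\begin{equation}\label{eq:Tn2}
T_n[\zeta]=\OO\big(t_n^{-\min(\gamma,1/2)}\Gamma_{t_n}\big)\quad\text{if }\gamma\ne1/2 .
\end{equation}
Taking $\gamma=\beta$ proves the claim for $t\ge1$. For $t\le1$ it follows from Theorem~\ref{thm:reg}.
\end{proof}

\subsection{The averaged heat kernel}

Let $q_t=\E u_t$, so that $\E P_tf=q_t*f$ for deterministic $f$. Note that $m_0(q_t)=1$ and $m_1(q_t)=0$.

\begin{proposition}\label{prop:ann}
For all $d\ge2$ and $t\ge0$, $|q_t-\bar p_t|\le C\la t^{-1/2}\Gamma_t$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We estimate the defect in the semigroup property,
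\[
\chi_t(x):=q_{2t}(x)-q_t*q_t(x)=\sum_y\cov\big(p_t(x,y),p_t(y,0)\big).
\]
By \eqref{eq:sens} and Theorem~\ref{thm:reg},
\[
\vd zp_t(x,y)=\OO\Big(\int_0^t\Gamma_{t-s}(x-z)\la s^{-1}\Gamma_s(z-y)\dd s\Big).
\]
So \eqref{eq:cov} gives
\[
|\chi_t(x)|\le C\int_0^t\!\!\int_0^t\frac{1}{\la s\la{s'}}\sum_{y,z}\Gamma_{t-s}(x-z)\,\Gamma_s(z-y)\,\Gamma_{t-s'}(y-z)\,\Gamma_{s'}(z)\dd s\dd s'.
\]
Summing first over $y$ and then over $z$, the sum is at most
\[
C\la{t+s-s'}^{-d/2}\,\Gamma_{t-s+s'}(x)\le C\la{t-|s-s'|}^{-1}\,\Gamma_t(x).
\]
When $s\le s'$ we have $\la{t-|s-s'|}\ge\la{t-s'}$, and the case $s\ge s'$ is symmetric. Integrating, we obtain
\begin{equation}\label{eq:chi}
|\chi_t|\le C\la t^{-1}\log^2(2+t)\,\Gamma_t\le C\la t^{-3/4}\Gamma_t .
\end{equation}

\textbf{Step 2.} Let $d_k=q_{t_k}-\bar p_{t_k}$. Suppose that $|d_k|\le Ct_k^{-\gamma}\Gamma_{t_k}$ for all $k\ge0$. By Proposition~\ref{prop:first} this is true for $\gamma=\beta$. We have
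\[
d_{k+1}=2\bar p_{t_k}*d_k+E_k,\qquad E_k=d_k*d_k+\chi_{t_k}.
\]
Put $E_{-1}=d_0$ and $\gamma'=\min(2\gamma,3/4)$. Then $|E_k|\le Ct_k^{-\gamma'}\Gamma_{t_k}$ by \eqref{eq:chi}. Moreover $m_0(E_k)=0$ and $m_1(E_k)=0$. Iterating the recursion,
\[
d_n=\sum_{k=-1}^{n-1}\frac{t_n}{t_{k+1}}\,\bar p_{t_n-t_{k+1}}*E_k,\qquad m_2(d_n)=\sum_{k=-1}^{n-1}\frac{t_n}{t_{k+1}}\,m_2(E_k).
\]
Since $m_2(d_n)/t_n\to0$, the second identity gives
\[
m_2(d_n)=-\sum_{k\ge n}\frac{t_n}{t_{k+1}}\,m_2(E_k)=O(t_n^{1-\gamma'}).
\]
By \eqref{eq:T2}, the first identity gives
\[
\big|d_n-\tfrac12m_2(d_n):\nabla^2\bar p_{t_n}\big|\le C\sum_{k<n}t_k^{-\gamma'}(t_k/t_n)^{1/2}\,\Gamma_{t_n}.
\]
Hence $\gamma$ can be replaced by $\min(\gamma',1/2)$, provided $\gamma'\ne1/2$. As $\beta$ is irrational, finitely many repetitions lead to $\gamma=1/2$. The case $t\le1$ follows from Theorem~\ref{thm:reg}.
\end{proof}

\subsection{The sharp estimate: proof of Theorem~\ref{thm:llt}}

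\begin{proof}[Proof of Theorem~\ref{thm:llt}]
By Propositions~\ref{prop:Q} and~\ref{prop:first}, stationarity and Lemma~\ref{lem:bar}(a), it remains to prove $F_t=\OO(\delta(t)\Gamma_t)$ for $t\ge2$. We split the sequence $\zeta$ from the proof of Proposition~\ref{prop:first} as $\zeta_k=\rho(0)\xi_k+\tilde\zeta_k$. Here $\xi_{-1}=0$, $\tilde\zeta_{-1}=F_{t_0}$, and for $k\ge0$,
\[
\xi_k=J_{t_k}\bar p_{3t_k/4},\qquad\tilde\zeta_k=J_{t_k}F_{3t_k/4}.
\]
Thus $F_{t_n}=\rho(0)T_n[\xi]+T_n[\tilde\zeta]$.

\textbf{Step 1.} We show that $\xi_k=\OO(t_k^{-1/2}\Gamma_{t_k})$. Write $t=t_k$. The mean is
\[
\E\xi_k=(q_{5t/4}-\bar p_t*q_{t/4})*\bar p_{3t/4}.
\]
It is $O(t^{-1/2}\Gamma_t)$ by Proposition~\ref{prop:ann}, and $m_1(\E\xi_k)=0$. By \eqref{eq:sens} and \eqref{eq:R2},
\begin{equation}\label{eq:dxi}
\vd z\xi_k(x)=\OO\Big(t^{-1}\Gamma_t(z)\int_0^{5t/4}\Gamma_s(x-z)\dd s\Big).
\end{equation}
The $\ell^2$ norm in $z$ of this bound is at most $Ct^{-1}\Gamma_t(x)\int_0^{5t/4}\la s^{-d/4}\dd s\le Ct^{-1/2}\Gamma_t(x)$. The claim follows from \eqref{eq:ES}.

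\textbf{Step 2.} The vector $Z_n=\sum_{k<n}m_1(\xi_k)$ has mean zero. Multiplying \eqref{eq:dxi} by $|x|$ and summing over $x$ and $k$, we get
\[
\vd zZ_n=\OO\Big(\sum_{k<n}t_k^{1/2}\,\Gamma_{t_k}(z)\Big)=\OO\big((1+|z|)^{1-d}e^{-c|z|/\sqrt{t_n}}\big).
\]
For $n\ge1$, the $\ell^2$ norm of this bound is at most $C$ if $d\ge3$, and at most $C(\log t_n)^{1/2}$ if $d=2$. By \eqref{eq:ES} and \eqref{eq:Tn}, $T_n[\xi]=\OO(\delta(t_n)\Gamma_{t_n})$.

\textbf{Step 3.} Suppose that $F_t=\OO(\la t^{-j\beta}\Gamma_t)$ for all $t$, where $j\beta<1/2$. This holds for $j=1$. By \eqref{eq:R3}, $\tilde\zeta_k=\OO(t_k^{-(j+1)\beta}\Gamma_{t_k})$. By \eqref{eq:Tn2} and Step 2,
\[
F_t=\OO\big((\delta(t)+t^{-(j+1)\beta})\,\Gamma_t\big)\quad\text{for }t\ge2 .
\]
If $(j+1)\beta>1/2$ we are done. Otherwise we repeat the argument with $j+1$ in place of $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
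(i) We know that $\rho>0$ on $\CC$. By Theorem~\ref{thm:llt}, $t^{d/2}p_t(x,y)\to\g_1(0)\rho(y)$ in $L^1(\PP)$. On the event $\{x\in\CC,\,y\notin\CC\}$ the left side vanishes, so $\rho=0$ off $\CC$. The probability of never entering $\CC$ is at most $\A_T\one_{\Z^d\setminus\CC}$, which tends to $0$ in $L^1(\PP)$ by Proposition~\ref{prop:Q}.

(ii) By (i) and Birkhoff's theorem for $\Q$, the time averages of $a$ along $X$ and $Y$ converge to $\bar a$ almost surely, from every starting point. Apply the functional central limit theorem for martingales.

(iii) The integral $\int_2^\infty|p_t(y,y)-\rho(y)\g_t(0)|\dd t$ has finite mean. So, almost surely, $\int_0^\infty p_t(y,y)\dd t=\infty$ exactly when $d=2$ and $\rho(y)>0$. The sink is a communicating class, and the claim follows from (i).

(iv) Along the times $t=n^{1/(d+2)}$, the claim follows from Theorem~\ref{thm:llt}, a union bound over $y$ with high moments, and the Borel--Cantelli lemma. Consecutive times differ by $O(t^{-d-1})$. Between them, use $|\partial_tp_t|\le1$ and $\sup_{t\ge2,\,y}\rho(y)|\partial_t\g_t(y)|<\infty$. The latter holds almost surely because $\rho(y)=\OO(1)$.
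\end{proof}

\section{Rates for the walk and for the Dirichlet problem}

In both proofs, Proposition~\ref{prop:ann} controls the mean, and \eqref{eq:ES} together with chaining controls the fluctuations.

\subsection{A Berry--Esseen estimate: proof of Theorem~\ref{thm:be}}

\begin{proof}[Proof of Theorem~\ref{thm:be}]
Let $A$ range over the closed half-spaces of $\R^d$ and the empty set. By Proposition~\ref{prop:ann} and Lemma~\ref{lem:bar}(a), $|\E P_t\one_A(0)-\int_A\g_t|\le Ct^{-1/2}$. It remains to bound the supremum of $|Z_A|$, where $Z_A=P_t\one_A(0)-\E P_t\one_A(0)$.

Let $f=\one_A-\one_{A'}$. Using \eqref{eq:sens}, and \eqref{eq:R1} with $p=0$ or $p=f(z)$, we get
\begin{gather*}
\vd z(Z_A-Z_{A'})=\OO\Big(\int_0^t\Gamma_{t-s}(z)\la s^{-1}b_s(z)\dd s\Big),\\
b_s(z)=\min\Big(\Gamma_s*|f|(z),\ e^{-c\dist(z,\partial A\cup\partial A')/\la s^{1/2}}\Big).
\end{gather*}
Let $\pi$ be the probability measure on $\Z^d$ proportional to $\Gamma_t$, with a sufficiently small constant $c$ in $\Gamma_t$. Put $\vartheta=\pi(A\triangle A')$. For $s\le t/2$,
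\[
\|\Gamma_{t-s}b_s\|_{\ell^2}^2\le Ct^{-d/2}\sum_z\Gamma_t(z)b_s(z)\le Ct^{-d/2}\min\big(\vartheta,(\la s/t)^{1/2}\big)\le Ct^{-1}\vartheta^{1/2}(\la s/t)^{1/4}.
\]
For $s\ge t/2$ we have $\Gamma_{t-s}b_s\le C\vartheta\,\Gamma_{t-s}$, whose $\ell^2$ norm is at most $C\vartheta\la{t-s}^{-1/2}$. Integrating in $s$ and applying \eqref{eq:ES}, we find
\[
Z_A-Z_{A'}=\OO\big(t^{-1/2}\pi(A\triangle A')^{1/4}\big).
\]
Half-spaces form a Vapnik--Chervonenkis class. By Dudley's theorem \cite{Du}, they therefore admit $\ep$-nets of size at most $C\ep^{-C}$ for the distance $\pi(A\triangle A')$, with $C$ depending only on $d$. The map $A\mapsto Z_A$ is continuous for this distance, because $\pi$ charges every site. Since $Z_\emptyset=0$, Lemma~\ref{lem:chain} finishes the proof.
\end{proof}

\subsection{Homogenization of the Dirichlet problem: proof of Theorem~\ref{thm:dir}}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
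Extend $\bar u$ to a compactly supported function on $\R^d$ and normalize so that $\|\bar u\|_{C^3(\R^d)}\le1$. Put
\[
\bar v=\bar u(\cdot/R),\qquad F=(R^{-2}-\bar L)\bar v,\qquad G=\int_0^\infty e^{-t/R^2}P_t\dd t,\qquad v=GF .
\]
Then $|F|+R|\nabla F|\le CR^{-2}$, and $\bar v=\int_0^\infty e^{-t/R^2}\bar P_tF\dd t$.

\textbf{Step 1.} We claim that $M:=\max_{B_{R+K}}|v-\bar v|=\OO(R^{-1})$. By Proposition~\ref{prop:ann},
\[
|\E v-\bar v|\le CR^{-2}\int_0^\infty e^{-t/R^2}\la t^{-1/2}\dd t\le CR^{-1}.
\]
By \eqref{eq:R1} with $p=F(z)$, we have $\D^2P_tF(z)=\OO(R^{-3}\la t^{-1/2})$, and so $\D^2v(z)=\OO(R^{-2})$. The resolvent identity gives $\vd zv(x)=G(x,z)\Delta_zv'$.

By Theorem~\ref{thm:reg}, $p_t(x,z)$ has an $\OO$-bound whose $\ell^2$ norm in $z$ is at most $C\la t^{-1/2}$. Summing the estimate for $\D^1$ along a lattice path, the difference $p_t(x,z)-p_t(y,z)$ has an $\OO$-bound with $\ell^2$ norm at most
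\[
C\la t^{-1/2}\min\big(1,|x-y|\la t^{-1/2}\big)\le C|x-y|^{1/2}\la t^{-3/4}.
\]
Integrate in $t$ and apply \eqref{eq:ES}. For $\tilde v=v-\E v$ this gives
\[
\tilde v(0)=\OO(R^{-1}),\qquad\tilde v(x)-\tilde v(y)=\OO\big(R^{-1}(|x-y|/R)^{1/2}\big).
\]
The claim follows from Lemma~\ref{lem:chain}.

\textbf{Step 2.} We have $Lv=\bar L\bar v+R^{-2}(v-\bar v)$, and $|\bar L\bar v-R^{-2}f(\cdot/R)|\le CR^{-3}$ in $B_R$. So $|L(u-v)|\le CR^{-2}(R^{-1}+M)$ in $B_R$. On $B_{R+K}\setminus B_R$ we have $|u-v|\le CR^{-1}+M$. By optional stopping and \eqref{eq:exit}, $|u-v|\le C(R^{-1}+M)$ in $B_R$. With Step 1, this proves the theorem.
\end{proof}

\section{Fluctuations of the invariant measure}

Let $f$ be deterministic with finite support. By Proposition~\ref{prop:first}, $\sum_xP_tf(x)\to\sum_xf(x)\rho(x)$ in every $L^q$. Sum \eqref{eq:sens} over $x$ and let $t\to\infty$, using \eqref{eq:R1} for domination. This gives
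\begin{equation}\label{eq:drho}
\vd z\sum_xf(x)\rho(x)=\rho(z)\int_0^\infty\Delta_zP'_sf\dd s .
\end{equation}
Under uniform ellipticity this is the sensitivity formula of \cite{GT}. The martingale argument in Step 4 below follows the approach of Biskup, Salvi and Wolff \cite{BSW} to the effective conductance.

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
\textbf{Step 1.} Take $f=\one_{B_R}$. For $s\le R^2$, \eqref{eq:R1} with $p=f(z)$ gives
\[
\D^2P_sf(z)=\OO\big(\la s^{-1}e^{-c\dist(z,\partial\B_R)/\la s^{1/2}}\big).
\]
This bound has $\ell^2$ norm at most $CR^{(d-1)/2}\la s^{-3/4}$. For $s\ge R^2$, taking $p=0$ gives a bound with $\ell^2$ norm at most $CR^ds^{-1-d/4}$. Both norms integrate to $CR^{d/2}$. Now (i) follows from \eqref{eq:drho}, \eqref{eq:ES} and $\E\rho=1$.

\textbf{Step 2.} For a symmetric matrix $M$, let $Q_M(x)=\frac12x\cdot Mx$. Then
\[
P_TQ_M=Q_M+\frac T2\,\bar a:M+\frac12\int_0^TP_s\big((a-\bar a):M\big)\dd s .
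\]
By \eqref{eq:decay} and \eqref{eq:R1}, $\D^2P_s\psi_e=\OO(\la s^{-13/10})$, which is integrable in $s$. Hence, as $T\to\infty$,
\begin{equation}\label{eq:Theta}
\Delta_zP'_TQ_M\to\Theta_z:M\quad\text{in every }L^q,
\end{equation}
where $\Theta_z=\OO(1)$ is a symmetric matrix. The field $\Theta$ is stationary in $(\omega,\omega')$, because translations change $Q_M$ only by affine functions.

\textbf{Step 3.} Fix $f\in C_c^\infty(\R^d)$; constants may now depend on $f$. Put $f_R=f(\cdot/R)$ and $W_z=\int_0^\infty\Delta_zP'_sf_R\dd s$. By \eqref{eq:R2} for $s\le R^2$ and \eqref{eq:R1} for $s\ge R^2$,
\begin{equation}\label{eq:fR}
\D^2P_sf_R(z)=\OO\big(R^d(s+R^2)^{-1}\Gamma_{s+R^2}(z)\big),\qquad\text{so}\quad W_z=\OO\big((1+|z|/R)^{-d}\big).
\end{equation}
We claim that
\begin{equation}\label{eq:W}
\lim_{R\to\infty}\ \sup_z\big\|W_z-\Theta_z:\mathsf H_f(z/R)\big\|_{L^4}=0 .
\end{equation}
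Let $\ep\in(0,1)$, $T=\ep^2R^2$ and $T_1=R^2/\ep$, with $R\ge1/\ep$. By \eqref{eq:fR},
\[
W_z=\Delta_zP'_T\int_0^{T_1}P'_sf_R\dd s+\OO(\ep).
\]
By \eqref{eq:alg}, $(P'_s-\bar P_s)f_R=\OO(C_\ep R^{-1/10})$ at every site, for $s\le T_1$. So by \eqref{eq:R1} we may replace the integral by $g=\int_0^{T_1}\bar P_sf_R\dd s$, at a cost $\OO(C_\ep R^{-1/10})$.

By Lemma~\ref{lem:bar}(a), $|\nabla^3g|\le C/R$, uniformly in $\ep$. Thus $g$ differs from $Q_{\nabla^2g(z)}$ plus an affine function by at most $C|y-z|^3/R$ at $y$. Using \eqref{eq:R1} once more,
\[
\Delta_zP_T'g=\Delta_zP'_TQ_{\nabla^2g(z)}+\OO(\ep).
\]
The central limit theorem for $\bar P_t$ gives $\nabla^2g(z)=\mathsf H_f(z/R)+O(\ep)+o(1)$ as $R\to\infty$, uniformly in $z$. With \eqref{eq:Theta}, letting $R\to\infty$ and then $\ep\to0$ proves \eqref{eq:W}.

\textbf{Step 4.} Order $\Z^d$ lexicographically. Let
\[
\mathsf P_z=\E[\,\cdot\mid\omega_y,\,y\le z]-\E[\,\cdot\mid\omega_y,\,y<z].
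\]
These are mutually orthogonal projections. For $Z\in L^2(\PP)$ we have $Z-\E Z=\sum_z\mathsf P_zZ$; this is clear for functions of finitely many sites and extends by density. Also $\mathsf P_zZ=-\mathsf P_z\vd zZ$.

Put $N_z=-\mathsf P_z[\rho(z)\Theta_z]$, a stationary field of martingale differences with $N_z=\OO(1)$. Note that $|\mathsf H_f(x)|\le C(1+|x|)^{-d}$. By \eqref{eq:drho}, \eqref{eq:fR}, \eqref{eq:W} and orthogonality,
\[
R^{-d/2}\sum_xf_R(x)(\rho(x)-1)-R^{-d/2}\sum_zN_z:\mathsf H_f(z/R)\ \longrightarrow\ 0\quad\text{in }L^2(\PP).
\]
Restricting the second sum to $z\in B_{\Lambda R}$ changes that term by at most $C\Lambda^{-d/2}$ in $L^2$. The remaining summands, with the factor $R^{-d/2}$, form a finite array of martingale differences whose maximum tends to $0$ in $L^2$. By the ergodic theorem, the sum of their squares converges in probability to $\int_{\B_\Lambda}\mathsf Q(\mathsf H_f)$, where $\mathsf Q(M)=\E(N_0:M)^2$. McLeish's central limit theorem \cite{Mc} states that under these two conditions the sum is asymptotically normal with that variance. Letting $\Lambda\to\infty$ proves (ii).
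\end{proof}

\appendix
\section{Appendix}

\subsection{The constant environment}

\begin{lemma}\label{lem:bar}
\begin{enumerate}[(a)]
\item For $\Lambda\ge1$, $0\le j\le4$ and $t\ge0$,
\[
|\nabla^j\bar p_t(x)|\le C_\Lambda\la t^{-(d+j)/2}e^{-\Lambda|x|/\la t^{1/2}}.
\]
For $t\ge1$, $|\bar p_t-\g_t|\le Ct^{-1/2}\Gamma_t$.
\item Let $s\ge1/2$, and let $t=2s$ or $t\ge4s$. If $\zeta=\OO(\Gamma_s)$, then
\begin{equation}\label{eq:T1}
\bar p_{t-2s}*\zeta=m_0(\zeta)\,\bar p_t-m_1(\zeta)\cdot\nabla\bar p_t+\OO\big((s/t)\,\Gamma_t\big).
\end{equation}
If moreover $m_0(\zeta)=0$ and $m_1(\zeta)=0$, then
\begin{equation}\label{eq:T2}
\bar p_{t-2s}*\zeta=\tfrac12m_2(\zeta):\nabla^2\bar p_t+\OO\big((s/t)^{3/2}\,\Gamma_t\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\varphi(\theta)=\sum_e\bar\omega(e)(e^{i\theta\cdot e}-1)$. The measure $\bar\omega$ has mean zero and its support generates $\Z^d$. Hence
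\[
\operatorname{Re}\varphi(\theta+i\xi)\le-c_\Lambda|\theta|^2+C_\Lambda|\xi|^2\quad\text{for }\theta\in[-\pi,\pi]^d,\ |\xi|\le\Lambda .
\]
In the formula $\bar p_t(x)=(2\pi)^{-d}\int e^{i\theta\cdot x+t\varphi(\theta)}\dd\theta$, shift the contour by $i\xi$, where $\xi=\Lambda\la t^{-1/2}x/|x|$. Each difference contributes a factor at most $C_\Lambda(|\theta|+|\xi|)$, and the first bound follows. For the second, shift the integral for $\g_t$ in the same way and use $\varphi(\theta)=-\frac12\theta\cdot\bar a\theta+O(|\theta|^3)$.

(b) If $t=2s$, every term has the size of the remainder. If $t\ge4s$, expand $\bar p_{t-2s}(x-y)$ around $y=0$ by Newton's formula, up to order $j-1$. Take $j=2$ for \eqref{eq:T1} and $j=3$ for \eqref{eq:T2}. In the latter case the terms that are constant or linear in $y$ sum to zero against $\zeta$. By (a), the remainder is at most $C|y|^jt^{-j/2}\Gamma_t(x)e^{c|y|/\sqrt t}$, with $c$ as small as we wish. It therefore contributes $\OO((s/t)^{j/2}\Gamma_t)$. Finally, $\partial_t\bar p_t=\bar L\bar p_t$ is controlled by second differences. So replacing $\bar p_{t-2s}$ by $\bar p_t$ changes each term by at most $Cs/t$ times its bound from (a).
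\end{proof}

\subsection{Chaining}

\begin{lemma}\label{lem:chain}
Let $(I,\varrho)$ be a pseudometric space of diameter at most $C$ that has $2^{-n}$-nets of size at most $C2^{Cn}$. Let $(Z_i)_{i\in I}$ have continuous paths, with $Z_i-Z_{i'}=\OO(\varrho(i,i')^{1/4})$. Then $\sup_{i,i'}|Z_i-Z_{i'}|=\OO(1)$.
\end{lemma}

\begin{proof}
Link each point of the $(n+1)$-st net to a nearest point of the $n$-th net. The maximum of the increments along these links has $L^q$ norm at most $Cq^C2^{Cn/q}2^{-n/4}$. For $q$ larger than a constant, the sum over $n$ is at most $Cq^C$.
\end{proof}

\end{document}
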